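\documentclass[10pt,a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\numberwithin{equation}{section}

\begin{document}

\title[$2$-class groups and the Eisenstein Hecke algebra]{The $2$-class groups of $\Q(\sqrt{-p})$ and the rank of Mazur's Eisenstein Hecke algebra}
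\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-trivial cyclic $2$-group is the $2$-class group of $\Q(\sqrt{-p})$ for infinitely many primes $p$. It follows that the rank of the $2$-adic Eisenstein Hecke algebra of prime level is unbounded, and that each of its possible values occurs infinitely often. For every negative fundamental discriminant $d$, we also find ideal classes of arbitrarily large $2$-power order in the fields $\Q(\sqrt{dp})$. Earlier results on these families, due to Milovic and Koymans, reach divisibility by $16$. The proof combines genus theory with an exact $2$-adic evaluation of class number relations at powers of an auxiliary prime.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section*{Introduction}
This paper determines which powers of $2$ exactly divide the class number of $\Q(\sqrt{-p})$ for infinitely many primes $p$. More generally, fix a negative fundamental discriminant $d$, and let $p$ run through the primes such that
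\begin{itemize}
\item $p\equiv1\pmod 4$, and
\item $p\nmid d$.
\end{itemize}
Then $dp$ is a fundamental discriminant. Write $\Cl(dp)$ for its class group, $h(dp)$ for the class number and $\Cl_2(dp)$ for the Sylow $2$-subgroup. By genus theory, the number of cyclic factors of $\Cl_2(dp)$ does not depend on $p$. The problem is to find how large these factors can be.

In the classical case $d=-4$ the group is cyclic. One expects $2^m$ to divide $h(-4p)$ for a set of primes of density $2^{-m}$. For $m\leq3$ this follows from the Tchebotarev theorem, the case $m=3$ resting on a criterion of Barrucand and Cohn (\cite{bc}). Cohn and Lagarias (\cite{cl}) conjectured that there is such a splitting criterion for every $d$ and $m$, and Stevenhagen (\cite{stev}) proved this for $m=3$. For $d=-4$ and $m=4$ there is none, if one assumes a conjecture on short character sums (\cite{spins}). Using sieve methods, Milovic (\cite{mil}) proved that $16\mid h(-4p)$ infinitely often, and Koymans (\cite{koy}) obtained the expected density. The analogous density for $d=-8$ is due to Koymans and Milovic (\cite{km}). To our knowledge, it was not known whether $32\mid h(-4p)$ for infinitely many $p$, nor whether $16$ exactly divides $h(-4p)$ for infinitely many $p$. More is known when several primes vary. Dominguez, Miller and Wong (\cite{dmw}) realized all cyclic $2$-groups with two varying primes, and Smith (\cite{smith}) found the distribution of the $2^m$-ranks over all imaginary quadratic fields. Neither method applies to a single varying prime.

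The same problem arises for modular curves. For $p\equiv1\pmod8$, the Hecke algebra of $S_2(\Gamma_0(p))$ has an Eisenstein maximal ideal of residue characteristic $2$. Let $g_2(p)$ be the $\Z_2$-rank of the completion at this ideal. Mazur (\cite[II.19]{mazur}) asked what can be said in general about the ranks of Eisenstein completions. Criteria for a given level were found by Merel (\cite{merel}), Calegari and Emerton (\cite{ce}), and Wake and Wang-Erickson (\cite{wwe}), but they do not decide whether the rank is bounded as the level varies. In characteristic $2$, Calegari and Emerton express $g_2(p)$ in terms of $\#\Cl_2(-4p)$.

Our argument uses three older ideas. Ideal classes of prescribed order come from elements whose norm is a high power, as in the work of Nagell (\cite{nagell}) and of Ankeny and Chowla (\cite{ac}). Class number relations give indivisibility of class numbers, as in the work of Hartung (\cite{hartung}) and Horie (\cite{horie}); Wiles (\cite{wiles}) combined the trace formula with auxiliary primes chosen by means of Galois representations. Finally, a congruence modulo a power of $2$ for a sum of divisor functions can force one of the arguments to be a prime times a square, a device going back to Bouniakowsky and Liouville. We construct a sum of class numbers in which every term is divisible by a large power of $2$, and by one more factor $2$ for each additional prime in the discriminant. The sum turns out to have the least valuation that this allows. Hence some term comes from a prime and has the least possible valuation.

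Section 1 proves the lower bound for the individual terms. In Section 2 we evaluate the sum in terms of modular forms of weight $2$. In Section 3 we choose the auxiliary primes and prove the theorem below. Section 4 contains the application to Hecke algebras, and estimates for the size and number of the primes obtained.

\begin{thm*}
Let $d$ be a negative fundamental discriminant with $r$ prime divisors, and let $p$ run through the primes congruent to $1$ modulo $4$ which do not divide $d$.
\begin{enumerate}[(i)]
\item Suppose that $d=-4$ or $d=-8$. For every $m\geq1$, there are infinitely many $p$ such that
\[ \Cl_2(dp)\simeq\Z/2^m\Z. \]
\item Suppose that $\Cl(d)$ has no element of order $4$. For every sufficiently large $m$, there are infinitely many $p$ such that
\[ \Cl_2(dp)\simeq\Z/2^m\Z\times(\Z/2\Z)^{r-1}. \]
\item For every $d$ and every $m\geq1$, there are infinitely many $p$ such that $\Cl(dp)$ has an element of order $2^m$.
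\end{enumerate}
Moreover, for every $j\geq1$ there are infinitely many primes $p\equiv1\pmod 8$ with $g_2(p)=2^j-1$.
\end{thm*}

We comment on the hypotheses. The discriminant must be negative for our sums to be finite. In (i) the relevant modular forms are explicit, so every $m$ can be treated. In (ii) the hypothesis on $\Cl(d)$ makes the valuation of the main term as small as genus theory permits, and $m$ is taken large to make the contribution of cusp forms negligible. Part (iii) uses the number of representations by two squares in place of the class number. This removes the hypothesis on $\Cl(d)$, but gives no upper bound for $\Cl_2(dp)$. We do not obtain the expected densities, and the method says nothing about Eisenstein ideals of odd residue characteristic.

\section{Notation and standard facts}
We fix an embedding $\overline\Q\hookrightarrow\overline\Q_2$, and write $v$ for the valuation with $v(2)=1$. We denote by $\omega(n)$ the number of primes dividing $n$, and by $\sigma(n)$ the sum of the divisors of $n$. If $\ell\equiv\pm3\pmod8$ and $a\geq1$, then
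\begin{equation}\label{lte}
v(\ell^{2^a}-1)=a+2.
\end{equation}

\subsection{Class numbers}
Let $D$ be a negative fundamental discriminant. We write $\chi_D$ for its Kronecker character and $w(D)$ for the number of units of $\Q(\sqrt D)$. By genus theory, $\Cl_2(D)$ is a product of exactly $\omega(D)-1$ non-trivial cyclic groups.

A positive integer $n\equiv0,3\pmod4$ is uniquely of the form $|D|k^2$, with $D$ as above and $k\geq1$. Its Hurwitz class number is
\begin{equation}\label{hurwitz}
H(n)=\frac{2h(D)}{w(D)}\sum_{j\mid k}\mu(j)\chi_D(j)\sigma(k/j).
\end{equation}
We put $H(n)=0$ for every other rational number $n$, including $n=0$. If $D<-4$, then $H(|D|k^2)$ is an integer multiple of $h(D)$. It also follows from (\ref{hurwitz}) that, for an odd prime $\ell$ and any integer $n$,
\begin{equation}\label{hecke}
H(\ell^2n)=\left(\ell+1-\leg{-n}{\ell}\right)H(n)-\ell H(n/\ell^2).
\end{equation}

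Let $r_k(n)$ be the number of representations of $n$ as a sum of $k$ squares. We use the following formulas of Gauss and Jacobi, in which $n$ is positive:
\begin{equation}\label{squares}
r_2(n)=4\sum_{j\mid n}\chi_{-4}(j),\qquad
r_3(n)=12H(4n)\quad(n\equiv1,2\bmod4),\qquad
r_4(2n)=24\sigma(n)\quad(n\text{ odd}).
\end{equation}

\subsection{Modular forms}\label{forms}
We put $q=e^{2\pi iz}$ and $\theta(z)=\sum_{n\in\Z}q^{n^2}$, and follow the conventions of \cite{shimura} for half-integral weight. In half-integral weight, the operators
\[ U_t:\sum a(n)q^n\mapsto\sum a(tn)q^n,\qquad V_t:\sum a(n)q^n\mapsto\sum a(n)q^{tn} \]
multiply the character of a form by $\leg{4t}{\cdot}$, and twisting by $\chi_{-4}$ preserves the character. In each case the level may increase. On forms of weight $3/2$ with real character $\chi$, the Hecke operator $T(\ell^2)$ at a prime $\ell$ not dividing the level replaces $a(n)$ by
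\begin{equation}\label{shim}
a(\ell^2n)+\chi(\ell)\leg{-n}{\ell}a(n)+\ell\,a(n/\ell^2)
\end{equation}
(\cite[Theorem 1.7]{shimura}).

By a theorem of Zagier (\cite[Chapter 2]{hz}), there are functions $b_k$ of $y=\operatorname{Im}z$ such that
\[ \mathcal H(z)=\sum_{n\geq1}H(n)q^n+\sum_{k\geq0}b_k(y)q^{-k^2} \]
transforms like $\theta^3$ under $\Gamma_0(4)$. The operators $U_t$, $V_t$ and the twist by $\chi_{-4}$ are finite linear combinations of affine substitutions in $z$, so they apply equally to $\mathcal H$.

Finally, let $\lambda$ be a system of eigenvalues of the operators $T_n$, $(n,L)=1$, on $M_2(\Gamma_0(L))$. There is a continuous representation
\[ \overline\rho_\lambda:\Gal(\overline\Q/\Q)\longrightarrow\GL_2(\overline\F_2), \]
unramified outside $2L$, such that $\overline\rho_\lambda(\Frob_\ell)$ has as characteristic polynomial the reduction of $X^2-\lambda(\ell)X+\ell$ for every prime $\ell\nmid2L$. For cusp forms this is due to Eichler and Shimura. For Eisenstein series it is a sum of two characters.

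\section{Ideal classes of large $2$-power order}
From now on we fix a negative fundamental discriminant $d$, and put $r=\omega(d)$. Let $d_0$ be the squarefree positive integer with $\Q(\sqrt d)=\Q(\sqrt{-d_0})$. We define a set $I\subset\Z$, and polynomials $Q_n$ for odd $n\geq1$, as follows.
\begin{itemize}
\item If $d=-4$, then $I$ is the set of odd integers and $Q_n(s)=2n-s^2$.
\item If $d\neq-4$, then $I=\Z$ and $Q_n(s)=n-4d_0s^2$.
\end{itemize}
Let $\ell\nmid d$ be an odd prime. Then $\ell s\in I$ if and only if $s\in I$, and
\begin{equation}\label{homog}
Q_{\ell^2n}(\ell s)=\ell^2Q_n(s).
\end{equation}
If $\ell\mid n$, then $dQ_n(s)$ is congruent modulo $\ell$ to $4s^2$ in the first case and to $4|d|d_0s^2$ in the second. Since $|d|d_0$ is a square,
\begin{equation}\label{split}
\leg{dQ_n(s)}{\ell}=1\qquad\text{if }\ell\mid n\text{ and }\ell\nmid s.
\end{equation}

\begin{lemma}\label{order}
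Let $\ell$ be an odd prime with $\chi_d(\ell)=-1$, let $e\geq2$ be even, and put $a=v(e)$. Let $s\in I$ be prime to $\ell$, with $Q_{\ell^e}(s)>0$, and write
\[ Q_{\ell^e}(s)=Pk^2 \]
with $P$ squarefree. Then the following hold.
\begin{enumerate}[(i)]
\item $P\equiv1\pmod4$ and $(P,d)=1$, so $dP$ is a fundamental discriminant.
\item $\ell$ splits in $K=\Q(\sqrt{dP})$, and $\leg{P}{\ell}=-1$. In particular, $P>1$.
\item If $\mathfrak l$ is a prime of $K$ above $\ell$, then the class of $\mathfrak l^e$ has order $2$. In particular, $\Cl(dP)$ has an element of order $2^{a+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $d=-4$, then $Q_{\ell^e}(s)\equiv1\pmod8$. Otherwise $Q_{\ell^e}(s)\equiv\ell^e\pmod{4d_0}$, and every prime dividing $d$ divides $2d_0$. This gives (i). By (\ref{split}) we have $\leg{dP}{\ell}=1$, which gives (ii).

For (iii), put
\[ (\gamma,A)=\begin{cases}\left(s+k\sqrt{-P},\ 2\right)&\text{if }d=-4,\\[2pt]
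\left(2d_0s+k\sqrt{-d_0P},\ d_0\right)&\text{if }d\neq-4.\end{cases} \]
Then $\gamma$ is an integer of $K$ of norm $A\ell^e$. The integer $A>1$ is squarefree and all its prime factors ramify in $K$. Thus there is a unique ideal $\mathfrak a$ of norm $A$, and $\mathfrak a^2=(A)$. The trace of $\gamma$ is prime to $\ell$, so only one of the two primes above $\ell$ divides $\gamma$. These two primes have inverse classes, so we may suppose that it is $\mathfrak l$. Then
\[ (\gamma)=\mathfrak a\,\mathfrak l^e. \]

We claim that $\mathfrak a$ is not principal. Since $|dP|\geq15$, the units of $K$ are $\pm1$. A generator of $\mathfrak a$ would therefore have square $\pm A$, and we would have $K=\Q(\sqrt{-A})$. This is false, because $d_0P$ is squarefree and different from $A$. Hence the class of $\mathfrak l^e$ has order $2$, and the order of the class of $\mathfrak l$ has valuation $a+1$.
\end{proof}

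\begin{coro}\label{term}
Keep the notation of Lemma \ref{order}. Then
\[ v\bigl(H(|d|Q_{\ell^e}(s))\bigr)\geq a+r. \]
If equality holds, then $P$ is prime and $\Cl_2(dP)\simeq\Z/2^{a+1}\Z\times(\Z/2\Z)^{r-1}$.
\end{coro}
\begin{proof}
The group $\Cl_2(dP)$ has $r+\omega(P)-1$ non-trivial cyclic factors, and one of them has order at least $2^{a+1}$. By (\ref{hurwitz}), and since $P>1$,
\[ v\bigl(H(|dP|k^2)\bigr)\geq v(h(dP))\geq a+r+\omega(P)-1\geq a+r. \]
If equality holds throughout, then $\omega(P)=1$, one factor has order $2^{a+1}$, and the others have order $2$.
\end{proof}

\section{Sums of class numbers}

\subsection{The terms prime to $\ell$}
For odd $n\geq1$, define
\[ c(n)=\sum_{s\in I}H(|d|Q_n(s)). \]
This is a finite sum. The only positive value of $Q_1$ on $I$ is $1$. Hence $c(1)=2H(4)=1$ if $d=-4$, and $c(1)=H(|d|)$ otherwise. In all cases, including $d=-3$,
\begin{equation}\label{seed}
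v(c(1))=v(h(d)).
\end{equation}
The terms to which Corollary \ref{term} applies make up the sum
\[ S(\ell,e)=\sum_{\substack{s\in I,\ s>0\\ \ell\nmid s}}H(|d|Q_{\ell^e}(s)). \]

\begin{prop}\label{prim}
Let $\ell$ be an odd prime with $\chi_d(\ell)=-1$, and let $e\geq2$ be even. Then
\[ 2S(\ell,e)=c(\ell^e)-\ell\,c(\ell^{e-2})-2c(1). \]
\end{prop}
\begin{proof}
Write $Q=Q_{\ell^{e-2}}$. The difference $c(\ell^e)-2S(\ell,e)$ is the sum of the terms of $c(\ell^e)$ whose index is divisible by $\ell$. By (\ref{homog}) it equals $\sum_{s\in I}H(\ell^2|d|Q(s))$. Applying (\ref{hecke}), we get
\[ c(\ell^e)-2S(\ell,e)=(\ell+1)c(\ell^{e-2})-\sum_{s\in I}\leg{dQ(s)}{\ell}H(|d|Q(s))-\ell\sum_{s\in I}H(|d|Q(s)/\ell^2). \]

If $e=2$, the first sum on the right is $\chi_d(\ell)c(1)=-c(1)$ and the second is zero. This gives the formula for $e=2$.

Suppose that $e\geq4$. By (\ref{split}), the Legendre symbol is $1$ when $\ell\nmid s$, and it is $0$ when $\ell\mid s$. So the first sum is $2S(\ell,e-2)$. Moreover, $\ell^2$ divides $dQ(s)$ if and only if $\ell\mid s$, so the second sum is $c(\ell^{e-4})$ by (\ref{homog}). Therefore
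\[ 2S(\ell,e)-2S(\ell,e-2)=\bigl(c(\ell^e)-\ell\,c(\ell^{e-2})\bigr)-\bigl(c(\ell^{e-2})-\ell\,c(\ell^{e-4})\bigr), \]
and the formula follows by induction.
\end{proof}

\subsection{The discriminants $-4$ and $-8$}
Let $\sum a(n)q^n=\eta(4z)^2\eta(8z)^2$. This is the newform of level $32$ attached to the curve $y^2=x^3-x$. For a prime $\ell\equiv1\pmod4$ we have $a(\ell)=\pi+\overline\pi$, where $\pi\in\Z[i]$ satisfies
\begin{equation}\label{primary}
\pi\overline\pi=\ell,\qquad\pi\equiv1\pmod{(1+i)^3}
\end{equation}
(see \cite[Chapter II]{koblitz}).

\begin{prop}\label{explicit}
Let $n\geq1$ be odd. If $d=-4$, then $c(n)=\sigma(n)$. If $d=-8$, then $c(n)=\frac12(\sigma(n)+a(n))$.
\end{prop}
\begin{proof}
These are classical class number relations, and we recall the proof. In a representation of $2n$ by four squares, exactly two of the squares are odd. By symmetry, the first one is odd in exactly half of the representations. Sorting each half by the first coordinate and using (\ref{squares}), we obtain
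\[ \sum_{s\text{ odd}}H(4(2n-s^2))=\sigma(n),\qquad\sum_{u\in\Z}H(8(n-2u^2))=\sigma(n). \]
The first identity is the case $d=-4$. For $d=-8$, $c(n)$ is the part of the second sum with $u$ even. It is thus enough to show that
\begin{equation}\label{twisted}
\sum_{u\in\Z}(-1)^uH(8(n-2u^2))=a(n).
\end{equation}
We have the product expansions
\begin{gather*}
\theta_0=\sum_{x\text{ even}}q^{x^2}=\frac{\eta(8z)^5}{\eta(4z)^2\eta(16z)^2},\qquad
\theta_1=\sum_{x\text{ odd}}q^{x^2}=\frac{2\eta(16z)^2}{\eta(8z)},\\
\theta_-=\sum_{u\in\Z}(-1)^uq^{4u^2}=\frac{\eta(4z)^2}{\eta(8z)}.
\end{gather*}
By (\ref{squares}), $3\theta_0\theta_1^2=\sum_{j\text{ odd}}r_3(2j)q^{2j}=12\sum_{j\text{ odd}}H(8j)q^{2j}$. Now (\ref{twisted}) follows by comparing the coefficients of $q^{2n}$ in $3\theta_0\theta_1^2\theta_-=12\eta(8z)^2\eta(16z)^2$.
\end{proof}

\subsection{General discriminants}

\begin{prop}\label{modular}
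There exist a positive multiple $L$ of $2d$, finitely many systems $\lambda_1,\dots,\lambda_t$ of eigenvalues of the operators $T_n$, $(n,L)=1$, on $M_2(\Gamma_0(L))$, and numbers $\kappa_1,\dots,\kappa_t\in\overline\Q$, such that
\[ c(n)=\sum_{i=1}^t\kappa_i\lambda_i(n) \]
for every $n\equiv1\pmod4$ prime to $L$.
\end{prop}
\begin{proof}
For $d=-4$ and $d=-8$ we use the expressions of Proposition \ref{explicit}, with $L=32$. In the remaining cases $d_0>1$. Apply to $\mathcal H$ the operator $U_{|d|}$. For each prime $u\mid2d$, remove the terms of index divisible by $u$, by means of $1-V_u\circ U_u$. Then average the result with its twist by $\chi_{-4}$. We obtain a function $F$ which transforms with weight $3/2$ and character $\leg{4d_0}{\cdot}$ under some $\Gamma_0(L)$. Its Fourier expansion is supported on the indices $j\equiv1\pmod4$ prime to $d$.

A prime factor of $d_0$ divides $d$ to an odd power. Hence $|d|j=-k^2$ is impossible for $j$ prime to $d$, and none of the terms $b_k(y)q^{-k^2}$ contributes to $F$. Thus
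\[ F=\sum_{\substack{j\equiv1\ (4)\\(j,d)=1}}H(|d|j)q^j \]
is holomorphic. It is also holomorphic at the cusps, because its coefficients have polynomial growth.

The form $\theta(4d_0z)$ has weight $1/2$ and the same character as $F$. After increasing $L$, the product $G=F\cdot\theta(4d_0z)$ therefore lies in $M_2(\Gamma_0(L))$. It has rational coefficients, and its $n$-th coefficient is $c(n)$ when $n\equiv1\pmod4$ is prime to $d$. The operators $T_n$ with $(n,L)=1$ are simultaneously diagonalizable. Write $G=\sum G_i$, where $G_i$ has algebraic coefficients and eigenvalues $\lambda_i$, and let $\kappa_i$ be the coefficient of $q$ in $G_i$. For $(n,L)=1$, the $n$-th coefficient of $G_i$ is $\kappa_i\lambda_i(n)$.
\end{proof}

We fix these data, which depend only on $d$. For a prime $\ell\nmid L$, let $\alpha_i=\alpha_i(\ell)$ and $\beta_i=\beta_i(\ell)$ be the roots of $X^2-\lambda_i(\ell)X+\ell$.

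\begin{coro}\label{formula}
Let $\ell\nmid L$ be a prime with $\chi_d(\ell)=-1$, and let $e\geq2$ be even. Then
\[ 2S(\ell,e)=(\ell^e-1)c(1)-\sum_{i=1}^t\kappa_i(\alpha_i^e-1)(\beta_i^e-1). \]
\end{coro}
\begin{proof}
The Hecke recursion gives $\lambda_i(\ell^e)-\ell\lambda_i(\ell^{e-2})=\alpha_i^e+\beta_i^e$. Even powers of $\ell$ are congruent to $1$ modulo $4$, and $\sum\kappa_i=c(1)$. Propositions \ref{prim} and \ref{modular} thus give $2S(\ell,e)=\sum\kappa_i(\alpha_i^e+\beta_i^e-2)$. Since $\alpha_i\beta_i=\ell$,
\[ \alpha_i^e+\beta_i^e-2=(\ell^e-1)-(\alpha_i^e-1)(\beta_i^e-1).\qedhere \]
\end{proof}

\section{The $2$-class groups of $\Q(\sqrt{dp})$}
In this section, $p$ always denotes a prime with $p\equiv1\pmod4$ and $p\nmid d$.

\subsection{Auxiliary primes}

\begin{lemma}\label{aux}
Let $\Sigma$ be a finite set of primes $p$. There exists a prime $\ell\nmid L$ with the following properties.
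\begin{enumerate}[(i)]
\item $\ell\equiv\pm3\pmod8$ and $\chi_d(\ell)=-1$.
\item $\leg{p}{\ell}=1$ for every $p\in\Sigma$.
\item $v(\alpha_i-1)>0$ and $v(\beta_i-1)>0$ for $i=1,\dots,t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M/\Q$ be a finite Galois extension which contains $\sqrt2$, $\sqrt d$ and the $\sqrt p$ for $p\in\Sigma$, and such that every $\overline\rho_{\lambda_i}$ factors through $\Gal(M/\Q)$. As $d<0$, the numbers $2$, $d$ and $p\in\Sigma$ are independent modulo squares. So there is $g\in\Gal(M/\Q)$ which changes the signs of $\sqrt2$ and $\sqrt d$ and fixes each $\sqrt p$. Every odd power of $g$ has the same properties, so we may suppose that $g$ has $2$-power order. Then each $\overline\rho_{\lambda_i}(g)$ is unipotent. By the Tchebotarev theorem, there is a prime $\ell\nmid L$, unramified in $M$, whose Frobenius is conjugate to $g$. This prime has the three properties.
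\end{proof}

\subsection{The exact structure}

\begin{thm}\label{exact}
Suppose that $\Cl(d)$ has no element of order $4$. There is an integer $m_0(d)$ such that, for every $m\geq m_0(d)$, infinitely many primes $p$ satisfy
\[ \Cl_2(dp)\simeq\Z/2^m\Z\times(\Z/2\Z)^{r-1}. \]
We can take $m_0(-4)=m_0(-8)=1$.
\end{thm}
\begin{proof}
For $d=-4$ or $-8$ and $m=1$, it is classical that every $p\equiv5\pmod8$ will do. So let $m\geq2$, and put $a=m-1$ and $e=2^a$. Let $\Sigma$ be any finite set of primes $p$, and choose $\ell$ as in Lemma \ref{aux}. We will show that
\begin{equation}\label{goal}
v(S(\ell,e))=a+r,
\end{equation}
provided that $m\geq m_0(d)$, where $m_0(d)$ does not depend on $\Sigma$ or $\ell$.

This is enough. By Corollary \ref{term}, every term of $S(\ell,e)$ has valuation at least $a+r$, so (\ref{goal}) forces some term to have valuation exactly $a+r$. The same corollary shows that the corresponding $P$ is a prime with the required $2$-class group. By Lemma \ref{order} (ii) we have $\leg P\ell=-1$, so $P\notin\Sigma$. As $\Sigma$ is arbitrary, there are infinitely many such primes.

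By hypothesis, $v(h(d))=r-1$. By (\ref{lte}) and (\ref{seed}), the first term in Corollary \ref{formula} has valuation $a+r+1$. Thus (\ref{goal}) follows if
\[ \mathcal E=\sum_{i=1}^t\kappa_i(\alpha_i^e-1)(\beta_i^e-1) \]
has valuation greater than $a+r+1$.

If $d=-4$, the only system of eigenvalues is $\sigma$, with roots $1$ and $\ell$. Hence $\mathcal E=0$.

If $d=-8$, then $\ell\equiv5\pmod8$, and $\mathcal E=\frac12(\pi^e-1)(\overline\pi^e-1)$ with $\pi$ as in (\ref{primary}). Repeated squaring gives $\pi^e\equiv1\pmod{(1+i)^{2a+3}}$. So $v(\mathcal E)\geq2a+2>a+2$, as required since $r=1$.

In general, the values of the $\lambda_i$ lie in a finite extension of $\Q_2$, and this has only finitely many quadratic extensions. So there is a finite extension $E/\Q_2$, depending only on $d$, which contains $\alpha_i(\ell)$ and $\beta_i(\ell)$ for all $i$ and $\ell$. The principal units of $E$ form a pro-$2$ group, in which $1+4\mathcal O_E$ is open. Choose $C$ such that $u^{2^C}\in1+4\mathcal O_E$ for every principal unit $u$. Then $v(u^{2^a}-1)\geq a-C+2$ for $a\geq C$. By Lemma \ref{aux} (iii) this applies to the $\alpha_i$ and $\beta_i$, and so
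\[ v(\mathcal E)\geq2(a-C+2)+\min_iv(\kappa_i). \]
The right hand side exceeds $a+r+1$ as soon as $a$ is larger than a constant depending only on $d$.
\end{proof}

\begin{rem}\label{minus4}
For $d=-4$, the proof applies to every prime $\ell\equiv3\pmod8$, and uses nothing about modular forms beyond (\ref{squares}). It rests on the identity
\[ \sum_{\substack{s>0\\(s,2\ell)=1}}H\bigl(4(2\ell^e-s^2)\bigr)=\frac{\ell^e-1}{2}\qquad(e\geq2\text{ even}). \]
For example, take $\ell=3$ and $e=4$. The positive values of $162-s^2$ which occur are $161=7\cdot23$ and the primes $137$, $113$ and $41$. The class numbers are $16$, $8$, $8$ and $8$, with sum $40$.
\end{rem}

\subsection{Arbitrary discriminants}

\begin{thm}\label{all}
For every negative fundamental discriminant $d$ and every $m\geq1$, there are infinitely many primes $p$ such that $\Cl(dp)$ has an element of order $2^m$.
\end{thm}
\begin{proof}
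By Theorem \ref{exact} we may suppose that $d\neq-4,-8$, so that $d$ has an odd prime factor. Let $\Sigma$ be a finite set of primes $p$. The numbers $-1$, $2$, $d$ and $p\in\Sigma$ are then independent modulo squares. Choose a prime $\ell$ such that
\[ \ell\equiv3\pmod8,\qquad\chi_d(\ell)=-1,\qquad\leg p\ell=1\quad(p\in\Sigma). \]

Let $R(n)$ be the number of integer solutions of $x^2+y^2+4d_0s^2=n$. The series $\Theta=\sum R(n)q^n=\theta(z)^2\theta(4d_0z)$ is a modular form of weight $3/2$, level $16d_0$ and character $\chi=\leg{4d_0}{\cdot}$. Let $V$ be the group of such forms with integer coefficients. It is finitely generated, and by (\ref{shim}) it is stable under $T=T(\ell^2)$.

Let $W$ be the finite group $\Hom(V,\Z/32\Z)$. For $b\geq0$, let $\phi_b\in W$ send a form to its coefficient of index $\ell^{2b}$, and put $\phi_{-1}=-\ell^{-1}\phi_0$. Since $\chi(\ell)\leg{-1}{\ell}=\chi_d(\ell)=-1$, formula (\ref{shim}) gives
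\[ \phi_{b+1}=\phi_b\circ T-\ell\phi_{b-1}\qquad(b\geq0). \]
The map $(\phi,\phi')\mapsto(\phi',\phi'\circ T-\ell\phi)$ is a permutation of $W^2$, because $\ell$ is odd. Choose $b\geq1$ divisible by $2^m$ and by the order of this permutation. Then $\phi_b=\phi_0$ and $\phi_{b-1}=\phi_{-1}$. Evaluating at $\Theta$, and using $R(1)=4$, we find
\begin{equation}\label{sixteen}
R(\ell^{2b})-R(\ell^{2b-2})\equiv4(1+\ell^{-1})\equiv16\pmod{32}.
\end{equation}

Since $\ell\equiv3\pmod4$, a solution of $x^2+y^2+4d_0s^2=\ell^{2b}$ with $\ell\mid s$ also has $\ell\mid x$ and $\ell\mid y$. So the left hand side of (\ref{sixteen}) counts the solutions with $\ell\nmid s$. Put $\varrho=r_2/4$. Pairing $s$ with $-s$ and dividing by $8$, we obtain
\[ \sum_{s}\varrho\bigl(Q_{\ell^{2b}}(s)\bigr)\equiv2\pmod4, \]
where $s$ runs over the positive integers prime to $\ell$ with $Q_{\ell^{2b}}(s)>0$.

By (\ref{squares}), $\varrho$ is multiplicative, and it is even at each odd power of an odd prime. If $Q_{\ell^{2b}}(s)=Pk^2$ with $P$ squarefree, the corresponding term is therefore divisible by $2^{\omega(P)}$. Some term is not divisible by $4$, and for this term $\omega(P)\leq1$. Apply Lemma \ref{order} with $e=2b$. It shows that $P$ is a prime congruent to $1$ modulo $4$, that $P\nmid d$ and $P\notin\Sigma$, and that $\Cl(dP)$ has an element of order $2^{v(b)+2}$. Since $v(b)\geq m$ and $\Sigma$ is arbitrary, the theorem follows.
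\end{proof}

\section{The rank of the Eisenstein Hecke algebra}
For $m\geq1$, let $\mathcal P_m$ be the set of primes $p\equiv1\pmod4$ with $v(h(-4p))=m$. If $m\geq2$, these primes are congruent to $1$ modulo $8$.

Let $p\equiv1\pmod8$ be prime, and let $\T$ be the Hecke algebra of $S_2(\Gamma_0(p))$. The Eisenstein ideal is generated by $w_p+1$ and the $T_\ell-\ell-1$ for primes $\ell\neq p$. Its index is the numerator of $(p-1)/12$, so together with $2$ it generates a maximal ideal $\mathfrak m$ (\cite[II.9]{mazur}). By definition, $g_2(p)$ is the $\Z_2$-rank of the completion $\T_{\mathfrak m}$.

\begin{thm}\label{rank}
The values of $g_2$ are exactly the integers $2^j-1$ with $j\geq1$, and each of them is taken at infinitely many primes. In particular, $g_2$ is unbounded.
\end{thm}
\begin{proof}
Calegari and Emerton (\cite[Theorem 1.1]{ce}) prove that if $p\equiv1\pmod8$ and $2^m$ is the largest power of $2$ dividing $h(-4p)$, then $g_2(p)=2^{m-1}-1$. For such $p$ we have $m\geq2$. So $g_2(p)=2^j-1$ if and only if $p\in\mathcal P_{j+1}$, and this set is infinite by Theorem \ref{exact}.
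\end{proof}

We end with a quantitative statement. It uses the following case of the Brun--Titchmarsh inequality of Thorner and Zaman (\cite{tz}). There are absolute constants $C_1$ and $C_2$ with this property. Let $K$ be a quadratic field of discriminant $D$, let $K'/K$ be a finite abelian extension of conductor $\mathfrak f$, and let $x\geq(|D|\,\mathbf N\mathfrak f)^{C_2}$. Then at most $C_1x/([K':K]\log x)$ primes of $K$ of norm at most $x$ have any given Frobenius in $\Gal(K'/K)$.

\begin{thm}
Let $m\geq2$. The least element of $\mathcal P_m$ is smaller than $2\cdot3^{2^{m-1}}$. For $0<\delta<2^{1-m}$, the series $\sum_{p\in\mathcal P_m}p^{-\delta}$ diverges.
\end{thm}
\begin{proof}
Put $e=2^{m-1}$. By Remark \ref{minus4} and Lemma \ref{order}, to each prime $\ell\equiv3\pmod8$ we can attach a prime $p(\ell)\in\mathcal P_m$ such that
\begin{itemize}
\item $p(\ell)<2\ell^e$ and $\leg{p(\ell)}{\ell}=-1$, and
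\item $\ell$ is the norm of a prime ideal whose class lies in $\Cl_2(-4p(\ell))$.
\end{itemize}
Taking $\ell=3$ gives the first assertion.

Suppose that the series converges for some $\delta<1/e$. Then $\mathcal P_m$ has $O(X^\delta)$ elements up to $X$. Since $\delta<1/2$, Siegel's lower bound for class numbers shows that $\sum_{p\in\mathcal P_m}1/h(-4p)$ converges. Fix $Y$ such that
\begin{equation}\label{tail}
2^{m+1}C_1\sum_{p\in\mathcal P_m,\ p>Y}\frac1{h(-4p)}<\frac12.
\end{equation}
Let $M$ be generated by $\zeta_8$ and the $\sqrt p$ with $p\in\mathcal P_m$, $p\leq Y$. Let $\mathcal L(x)$ be the set of primes $\ell\leq x$ such that $\ell\equiv3\pmod8$ and $\leg p\ell=1$ for all these $p$. These conditions prescribe the Frobenius of $\ell$ in $M$, so
\begin{equation}\label{count}
\#\mathcal L(x)\sim\frac{x}{[M:\Q]\log x}\qquad(x\to\infty).
\end{equation}
For $\ell\in\mathcal L(x)$ we have $Y<p(\ell)<2x^e$. Define $B$ by $B(\frac12-\delta)=2$. We count the $\ell\in\mathcal L(x)$ according to the value $p=p(\ell)$.

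Suppose first that $p>(\log x)^B$. Then $\ell$ is represented by one of $2^m$ reduced forms of discriminant $-4p$. Let $A$ be the first coefficient of such a form. It is the least non-zero value, so we may assume $A\leq x$. The vectors with second coordinate zero give at most one prime value. Among the vectors of value at most $x$, the second coordinate has absolute value at most $\sqrt{Ax/p}$, and each choice of it leaves at most $3\sqrt{x/A}$ choices for the first. So the form represents at most $1+6x/\sqrt p$ primes up to $x$. Summing over $p$, the number of $\ell$ in this case is
\[ O\Bigl(x^{e\delta}+x(\log x)^{-B(1/2-\delta)}\sum_{p\in\mathcal P_m}p^{-\delta}\Bigr)=o(x/\log x). \]

Suppose now that $Y<p\leq(\log x)^B$. Let $K=\Q(\sqrt{-p})$, and let $K'$ be the compositum of $M$ and the Hilbert class field of $K$. We have $K\not\subset M$, because $p$ is unramified in $M$. The intersection of $KM$ with the Hilbert class field lies in the genus field, which is quadratic over $K$. Hence
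\[ [K':K]\geq\tfrac12h(-4p)[M:\Q]. \]
The conductor of $K'/K$ divides the conductor of $M$, which is fixed. So the Brun--Titchmarsh inequality applies to all these $p$ once $x$ is large. A prime of $K$ above $\ell$ has degree one and its class lies in $\Cl_2(-4p)$, so its Frobenius belongs to a fixed subset of $\Gal(K'/K)$ with at most $2^m$ elements. By (\ref{tail}), the number of $\ell$ in this case is at most
\[ \sum_{p\in\mathcal P_m,\ p>Y}\frac{2^{m+1}C_1x}{h(-4p)[M:\Q]\log x}<\frac{x}{2[M:\Q]\log x}. \]
The two estimates together contradict (\ref{count}).
\end{proof}

\begin{thebibliography}{DMW13}

\bibitem[AC55]{ac} N.~C. Ankeny and S.~Chowla, \emph{On the divisibility of the class number of quadratic fields}, Pacific J. Math. \textbf{5} (1955).

\bibitem[BC69]{bc} P.~Barrucand and H.~Cohn, \emph{Note on primes of type $x^2+32y^2$, class number, and residuacity}, J. Reine Angew. Math. \textbf{238} (1969).

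\bibitem[CE05]{ce} F.~Calegari and M.~Emerton, \emph{On the ramification of Hecke algebras at Eisenstein primes}, Invent. Math. \textbf{160} (2005).

\bibitem[CL83]{cl} H.~Cohn and J.~C. Lagarias, \emph{On the existence of fields governing the $2$-invariants of the classgroup of $\Q(\sqrt{dp})$ as $p$ varies}, Math. Comp. \textbf{41} (1983).

\bibitem[DMW13]{dmw} C.~Dominguez, S.~J. Miller and S.~Wong, \emph{Quadratic fields with cyclic $2$-class groups}, J. Number Theory \textbf{133} (2013).

\bibitem[Har74]{hartung} P.~Hartung, \emph{Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory \textbf{6} (1974).

\bibitem[Hor90]{horie} K.~Horie, \emph{Trace formulae and imaginary quadratic fields}, Math. Ann. \textbf{288} (1990).

\bibitem[HZ76]{hz} F.~Hirzebruch and D.~Zagier, \emph{Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus}, Invent. Math. \textbf{36} (1976).

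\bibitem[KM19]{km} P.~Koymans and D.~Milovic, \emph{On the $16$-rank of class groups of $\Q(\sqrt{-2p})$ for primes $p\equiv1\bmod4$}, Int. Math. Res. Not. (2019).

\bibitem[KM21]{spins} P.~Koymans and D.~Milovic, \emph{Joint distribution of spins}, Duke Math. J. \textbf{170} (2021).

\bibitem[Kob93]{koblitz} N.~Koblitz, \emph{Introduction to elliptic curves and modular forms}, second ed., Graduate Texts in Mathematics, vol.~97, Springer, 1993.

\bibitem[Koy20]{koy} P.~Koymans, \emph{The $16$-rank of $\Q(\sqrt{-p})$}, Algebra Number Theory \textbf{14} (2020).

\bibitem[Maz77]{mazur} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977).

\bibitem[Mer96]{merel} L.~Merel, \emph{L'accouplement de Weil entre le sous-groupe de Shimura et le sous-groupe cuspidal de $J_0(p)$}, J. Reine Angew. Math. \textbf{477} (1996).

\bibitem[Mil17]{mil} D.~Milovic, \emph{The infinitude of $\Q(\sqrt{-p})$ with class number divisible by $16$}, Acta Arith. \textbf{178} (2017).

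\bibitem[Nag22]{nagell} T.~Nagell, \emph{\"Uber die Klassenzahl imagin\"ar-quadratischer Zahlk\"orper}, Abh. Math. Sem. Univ. Hamburg \textbf{1} (1922).

\bibitem[Shi73]{shimura} G.~Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. (2) \textbf{97} (1973).

\bibitem[Smi17]{smith} A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem[Ste88]{stev} P.~Stevenhagen, \emph{Ray class groups and governing fields}, Ph.D. thesis, University of California, Berkeley, 1988.

\bibitem[TZ18]{tz} J.~Thorner and A.~Zaman, \emph{A Chebotarev variant of the Brun--Titchmarsh theorem and bounds for the Lang--Trotter conjectures}, Int. Math. Res. Not. (2018).

\bibitem[Wil15]{wiles} A.~Wiles, \emph{On class groups of imaginary quadratic fields}, J. London Math. Soc. (2) \textbf{92} (2015).

\bibitem[WWE20]{wwe} P.~Wake and C.~Wang-Erickson, \emph{The rank of Mazur's Eisenstein ideal}, Duke Math. J. \textbf{169} (2020).

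\end{thebibliography}

\end{document}
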